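# Effective b-semiampleness in bounded coregularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the effective b-semiampleness conjecture of Prokhorov and Shokurov for lc-trivial fibrations of arbitrary relative dimension whose generic fiber has coregularity at most two. The constant depends only on the coefficient set. In higher coregularity we obtain a constant that is again independent of the dimension, provided the maximal rationally connected quotient of the source has no Calabi–Yau factor. The main point is to descend sections of the Hodge line bundle from the source, although the minimal lc centers are defined only over field extensions of unbounded degree. In an appendix, we construct klt degenerations of $\mathbb P^n$, for $n\ge4$, that have no 1-complement.

## 1. Introduction

For an lc-trivial fibration $f:(X,D)\to Y$, the canonical bundle formula reads
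$$K_X+D\sim_{\mathbb Q}f^*(K_Y+D_Y+M_Y),$$
and $M_Y$ is the trace of a b-divisor $\mathbf M$. We always assume that the generic fiber $(X_\eta,D_\eta)$ is a projective lc pair, so that $D_\eta\ge0$. An integer $N$ with $N(K_{X_\eta}+D_\eta)\sim0$ determines $N\mathbf M$ up to linear equivalence.

Prokhorov and Shokurov conjectured that $\mathbf M$ is b-semiample, and moreover that $I\mathbf M$ is b-free for an integer $I$ depending only on the dimension and on the coefficients of $D_\eta$ [PS09, Conj. 7.13]. The first statement is now a theorem [BFMT]. The second is open. It was proved in relative dimension two, when $D_\eta\ne0$, as an application of the moduli theory of boundary polarized CY pairs [ABB+].

The b-divisor $\mathbf M$ depends only on the *source* of the geometric generic fiber, which is the klt CY pair induced on a minimal lc center of a dlt modification. The dimension of the source is the *coregularity*. One may therefore ask whether $I$ can be bounded in terms of the coregularity in place of the dimension.

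### 1.1. Main results

For a DCC set $\Lambda\subset\mathbb Q\cap[0,1]$, a single integer $N$ trivializes the log canonical divisor of every lc CY pair with coefficients in $\Lambda$ and coregularity at most two [FFMP, Thm. 6]. We use this integer to normalize $\mathbf M$ in the first theorem.

**Theorem 1.1.** *Let $\Lambda\subset\mathbb Q\cap[0,1]$ be a DCC set. There is an integer $I=I(\Lambda)>0$ with the following property. If $(X,D)\to Y$ is an lc-trivial fibration whose generic fiber has coefficients in $\Lambda$ and coregularity at most two, then $I\mathbf M$ is b-free.*

Neither $\dim X$ nor $\dim Y$ enters the constant.

To state the general result, let $Q$ be a minimal model of the maximal rationally connected (MRC) quotient of the source. It satisfies $K_Q\sim_{\mathbb Q}0$; see Proposition 6.1. We say that $Q$ *has no Calabi–Yau factor* if it has a quasi-étale cover that is a product of an abelian variety and irreducible symplectic varieties, as in [HP19]. This is automatic when $\dim Q\le2$.

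**Theorem 1.2.** *For positive integers $c$, $N$ and $d$, there is an integer $I=I(c,N,d)>0$ with the following property. Let $(X,D)\to Y$ be an lc-trivial fibration whose generic fiber has coregularity at most $c$ and satisfies $N(K_{X_\eta}+D_\eta)\sim0$. Assume that one of the following holds.*

1. *$Q$ has no Calabi–Yau factor.*
2. *$h^1(\mathcal O_Q)=h^2(\mathcal O_Q)=0$, and $Q$ is crepant birational to a canonical variety with an ample line bundle of degree at most $d$.*

*Then $I\mathbf M$ is b-free.*

The index $N$ can be bounded in terms of $c$ and a DCC set containing the coefficients [HLS26b, Cor. 7.19]. So in case (1) the constant depends only on the coregularity and the coefficient set.

**Corollary 1.3.** *In Theorem 1.1 or 1.2, assume that $(X,D)$ is an lc pair. Then there is an effective Weil divisor $G$ on $Y$ such that $(Y,D_Y+\frac1IG)$ is lc and*
$$I(K_X+D)\sim If^*(K_Y+D_Y+\tfrac1IG).$$

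These results fall short of the full conjecture. We cannot treat a Calabi–Yau factor without a boundedness hypothesis. In coregularity three, the only sources left out are those birational to a quasi-étale quotient of a strict Calabi–Yau threefold.

### 1.2. Sketch of proof

Let $K=\mathbb C(Y)$. The usual reduction to the source [FG14, FL19] replaces $K$ by the field of definition of a minimal lc center, and then takes norms of sections. This multiplies $I$ by the degree of the extension, and the degree is unbounded as the dimension grows. For example, take $\mathbb P^n_K$ with the norm form of a field extension of degree $n+1$ as its boundary.

We use only one consequence of the existence of the fibration: the source is crepant birational to each of its Galois conjugates. This property passes to $Q$ and to the general fiber $R$ of the MRC fibration of the source. The moduli part is the sum of a contribution from each.

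For $R$, and for $Q$ in case (2), we prove that a Galois invariant crepant birational class has a representative over an extension of bounded degree (Theorem 3.1). The proof deforms birational maps to very general points of the parameter space, where they can be counted by a period map.

This method does not apply in case (1), since birational maps need not deform when $h^2(\mathcal O)\ne0$. There we construct automorphic forms of bounded weight for a subgroup of bounded index in the full stabilizer of a Mumford–Tate domain.

### 1.3. Appendix

The construction of the moduli space of plane curve pairs in [ABB+] relies on 1-complements of degenerations of $\mathbb P^2$. Appendix A shows that klt degenerations of $\mathbb P^n$ need not have a 1-complement when $n\ge4$. It is independent of the rest of the paper.

### 1.4. Relation to other work

Effective b-semiampleness was previously proved in the following cases, each with the relative dimension fixed:

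- relative dimension one [PS09];
- relative dimension two with nonzero boundary [ABB+];
- abelian fibers, and primitive symplectic fibers with fixed second Betti number [EFGMS];
- klt fibers with big boundary [BFMT, Cor. 7.8], [HLS26a, Cor. 5.15].

Bounds in terms of the coregularity are known for the denominators of $\mathbf M$ [FFMP], [HLS26b, Thm. 1.6]. The latter paper also bounds the order of $\mathbf M$ when it is numerically trivial, which includes coregularity zero. Theorems 1.1 and 1.2 give such bounds for base point freeness.

Proposition 3.3 is a uniform version, for pairs with $h^1(\mathcal O)=h^2(\mathcal O)=0$, of finiteness results of Serebrennikov [Ser26]. Lemma 3.2 adapts an argument of de Fernex and Hacon [dFH11]. Section 4 is a standard consequence of [BFMT], and Section 6 combines arguments of Zhang [Zha05] and Ambro [Amb05].

### 1.5. Structure of the paper

Section 2 describes the moduli part as a function on valuations. Section 3 bounds fields of definition, and Section 4 deduces freeness for bounded classes of sources. Section 5 treats abelian and symplectic factors. Section 6 splits a source along its MRC fibration, and Section 7 proves the results stated above.

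## 2. Preliminaries

### 2.1. Conventions

We work over $\mathbb C$ and follow [Kol13] for singularities of pairs. Throughout, $K$ is a finitely generated extension of $\mathbb C$, and $G_K=\mathrm{Gal}(\overline K/K)$. The field $\overline K$ is isomorphic to $\mathbb C$ over $\overline{\mathbb Q}$, so algebraic statements about complex varieties apply over $\overline K$.

A *CY pair* is a projective lc pair $(S,B)$ with $K_S+B\sim_{\mathbb Q}0$. Families of pairs are projective and locally stable.

An *$N$-form* on a variety $V$ is a nonzero rational section $\omega$ of $\mathcal O(NK_V)$. We only consider forms with at most logarithmic poles, meaning that $(V,-\frac1N\operatorname{div}\omega)$ is sub-lc. If $(S,B)$ is a CY pair with $N(K_S+B)\sim0$, a generator of $H^0(S,N(K_S+B))$ is such a form.

We call $(V,\omega)$ and $(V',\omega')$ *equivalent* if some birational map pulls $\omega'$ back to $\omega$. Over $\overline K$, we call $(V,\omega)$ *invariant* if it is equivalent to each of its $G_K$-conjugates. A CY pair is *invariant* if it is crepant birational to each of its conjugates.

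We will use the following uniform bounds, which build on work of OpenAI cited in [HLS26b].

**Theorem 2.1** ([HLS26b, Thm. 1.1(i) and Cor. 1.5]). *Fix $c$ and $N$.*

1. *There is a multiple $N'$ of $N$ with the following property. Let $(S,B)$ be a klt CY pair of dimension at most $c$ with either $N(K_S+B)\sim0$ or $B=0$. Then $N'(K_S+B)\sim0$, and every crepant birational self-map acts trivially on $H^0(S,N'(K_S+B))$.*
2. *Let $V$ be a resolution of a canonical projective variety of dimension $n\le c$ with trivial canonical divisor. The smallest rational Hodge substructure of $H^n(V,\mathbb Q)$ containing $H^{n,0}(V)$ has rank bounded in terms of $c$.*

### 2.2. The moduli part as a function on valuations

Let $\mathcal V$ be the set of $\mathbb Q$-valued valuations of $\overline K$ whose restriction to $K$ is a positive multiple of a divisorial valuation.

Let $(V,\omega)$ be a projective variety with an $N$-form over $\overline K$, and let $v\in\mathcal V$. Choose a finite extension $L/K$ over which $(V,\omega)$ is defined. Choose a smooth model $Z$ of $L$ on which $v|_L=a\cdot\operatorname{ord}_P$ for a prime divisor $P$, and a normal projective model $\pi:\mathcal W\to Z$ of $V$. Regard $\omega$ as a rational section of $\mathcal O(NK_{\mathcal W/Z})$, and put $\mathcal D=-\frac1N\operatorname{div}\omega$. Define
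$$\mu(V,\omega)(v):=a\big(\operatorname{lct}_P(\mathcal W,\mathcal D;\pi^*P)-1\big),$$
where the threshold is computed over the generic point of $P$. Then $\mu(V,\omega^k)=\mu(V,\omega)$, and
$$\mu(V,g\omega)(v)=\mu(V,\omega)(v)+v(g)/N\qquad\text{for }g\in\overline K{}^*.$$

If $(X,D)\to Y$ is an lc-trivial fibration and $\omega$ generates $H^0(N(K_{X_\eta}+D_\eta))$, the definition of the discriminant gives
$$\mathbf M=\sum_P\mu(X_\eta,\omega)(\operatorname{ord}_P)\,P.\tag{2.1}$$

The following properties are standard; compare [Amb05, Prop. 3.1] and [FG14]. We need them as equalities of functions, so we recall the arguments.

**Lemma 2.2.**

1. *The function $\mu(V,\omega)$ is independent of the choices. It is unchanged by pullback along a generically finite dominant rational map $V'\dashrightarrow V$.*
2. *$\mu(V_1\times V_2,\omega_1\boxtimes\omega_2)=\mu(V_1,\omega_1)+\mu(V_2,\omega_2)$.*
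3. *Let $(F,D_F)$ be a geometrically integral dlt CY pair over $K$. Let $\omega$ generate $H^0(N(K_F+D_F))$, with $N$ even. Let $\omega_S$ be its residue on a minimal lc center $S$ of $F_{\overline K}$, where $S=F_{\overline K}$ in the klt case. Then $(S,\omega_S)$ is invariant, and $\mu(F,\omega)=\mu(S,\omega_S)$.*

*Proof.* (1) Let $\alpha$ be a local generator of $\mathcal O_Z(K_Z+P)$. The number $\operatorname{lct}_P-1$ is the minimum of $A(E)/\operatorname{ord}_E(\pi^*P)$ over divisors $E$ dominating $P$. Here $A$ is the log discrepancy for the sub-pair defined by $\omega\otimes\alpha^N$. Under a generically finite cover, numerator and denominator are both multiplied by the ramification index. Under a finite extension of $L$, the form $\alpha$ pulls back to a generator of the same kind.

(2) After a finite base change, choose semistable models on which the fiber and $\mathcal D_i$ have snc support. Rescale $\omega_i$ so that the largest coefficient in $\mathcal D_i$ of a component of the fiber is zero. Then both summands vanish at $v$. The fiber product is toroidal with reduced fiber, so the left side vanishes as well.

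(3) Galois conjugates of $S$ are minimal lc centers. Any two of these are birational by a map preserving residues [Kol16, Prop. 14]. This proves invariance.

After a finite base change, semistable reduction and [HX13, Thm. 1.1] give a dlt model $(\mathcal F,\mathcal D+\mathcal F_0)$ over the valuation ring. It has reduced special fiber, satisfies $K_{\mathcal F}+\mathcal D\sim_{\mathbb Q}0$, and has generic fiber crepant birational to $(F,D_F)$. Thus $\operatorname{div}\omega=-N\mathcal D+b\mathcal F_0$ for some $b$.

Let $\mathcal S$ be the closure of a minimal lc center of the generic fiber. By [Kol16, Thm. 1] we may use it in place of $S$. By adjunction, $(\mathcal S,\operatorname{Diff}^*\mathcal D+\mathcal S_0)$ is dlt, and the residue has divisor $-N\operatorname{Diff}^*\mathcal D+b\mathcal S_0$. Both functions therefore take the value $b/N$ at the normalized valuation. ∎

### 2.3. Freeness

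**Definition 2.3.** A $G_K$-invariant function $\mu:\mathcal V\to\mathbb Q$ is *$I$-free over $K$* if there are $g_1,\dots,g_r\in K$ such that
$$\min_iv(g_i)=-I\mu(v)\qquad\text{for all }v\in\mathcal V.\tag{2.2}$$

In the situation of (2.1), this says exactly that $I\mathbf M$ is b-free. A sum of $I$-free functions is $I$-free, and an $I$-free function is $kI$-free for every $k\ge1$.

**Lemma 2.4.** *Let $\mu$ be $G_K$-invariant. Suppose that (2.2) holds for a tuple $g\in\overline K{}^r$ whose Galois orbit has $e$ elements. Then $\mu$ is $eI$-free over $K$.*

*Proof.* Every conjugate $g'$ of $g$ satisfies (2.2). The polynomial $\prod_{g'}(\sum_ig_i'x_i)$ has coefficients in $K$. By Gauss's lemma, the minimum of their valuations is $-eI\mu(v)$. ∎

## 3. Fields of definition

In this section, we show that an invariant CY pair from a bounded class descends to an extension of bounded degree.

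Fix $c$, $N$ and $d$. Let $\mathcal P=\mathcal P(c,N,d)$ be the set of isomorphism classes of triples $(S,B,A)$ such that

- $(S,B)$ is a klt CY pair of dimension at most $c$ with $N(K_S+B)\sim0$,
- $h^1(\mathcal O_S)=h^2(\mathcal O_S)=0$, and
- $A$ is an ample line bundle of degree at most $d$.

We use the same notation over $\overline K$.

**Theorem 3.1.** *There is an integer $\nu=\nu(c,N,d)$ with the following property. Let $(S,B)$ be an invariant CY pair over $\overline K$ that is crepant birational to a member of $\mathcal P$. Then it is crepant birational to a member of $\mathcal P$ defined over an extension of $K$ of degree at most $\nu$.*

### 3.1. Deforming birational maps

**Lemma 3.2.** *Let $(\mathcal S,\mathcal B)\to C$ be a family of klt CY pairs over a smooth pointed curve, with $N(K_{\mathcal S/C}+\mathcal B)\sim0$. Assume that the special fiber $(S,B)$ is $\mathbb Q$-factorial and terminal, and is crepant birational to $(S',B',A')\in\mathcal P$.*

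*Then, over an étale neighborhood of the base point, $(S',B',A')$ is the special fiber of a family of members of $\mathcal P$ that are crepant birational to the corresponding fibers of $(\mathcal S,\mathcal B)$.*

*Proof.* Since $(S,B)$ is terminal and $B'\ge0$, the map $S\dashrightarrow S'$ extracts no divisor. Pull $A'$ back to a common resolution and push it forward to $S$. The resulting divisor $L$ is big and movable, and its section ring is that of $A'$.

Both varieties have rational singularities, so $h^2(\mathcal O_S)=0$. Hence $L$ extends to a $\mathbb Q$-line bundle $\mathcal L$ after an étale base change. The total space is $\mathbb Q$-factorial near $S$ by [KM92, §12.1]. Fix a relatively ample $\mathcal A$, and put $\mathcal L_s=(1-s)\mathcal A+s\mathcal L$.

Suppose that $s\in[0,1]$ is rational and $\mathcal L_s$ is relatively big. After shrinking $C$, choose $0\le\Gamma\sim_{\mathbb Q}\mathcal L_s$ not containing $S$. Choose $\varepsilon>0$ such that $(S,B+\varepsilon\Gamma|_S)$ is terminal, and run a $(K_{\mathcal S}+\mathcal B+\varepsilon\Gamma)$-MMP with scaling over $C$ [BCHM]. The special fiber remains normal, since the pair obtained by adding it to the boundary remains plt.

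Every step is an isomorphism in codimension one on the special fiber. Indeed, no divisor is contracted, because $\mathcal L_s|_S$ is movable. No divisor is extracted, because its discrepancy over $(S,B+\varepsilon\Gamma|_S)$ would be at most zero. On the final model $\mathcal L_s$ is nef, so its volume on a general fiber equals $\operatorname{vol}(\mathcal L_s|_S)$.

The latter volume is positive on all of $[0,1]$. By continuity of the volume, $\mathcal L_s$ is relatively big for every $s\in[0,1]$.

Now take $s=1$, and let $\mathcal S'\to C$ be the ample model of $\mathcal L$, with the pushforward boundary. By Kawamata–Viehweg vanishing on the minimal model, its formation commutes with restriction to the special fiber. That fiber is therefore $(S',B')$. Finally, $A'$ extends after a further étale base change, because $h^2(\mathcal O_{S'})=0$. ∎

### 3.2. Counting birational models

The set $\mathcal P$ is bounded, by effective base point freeness and the inequality $B\cdot A^{n-1}\le(n+1)A^n$, where $n=\dim S$. Isomorphism of polarized pairs is a constructible relation on a parameter space. Taking multisections of this relation, we get a family over a $\overline{\mathbb Q}$-scheme $T$ of finite type. Its fibers are the members of $\mathcal P$, and each member occurs a bounded number of times.

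These properties persist when we stratify $T$ and pass to finite covers of the strata. By Noetherian induction, we may thus assume that $T=\bigsqcup T_j$ with each $T_j$ smooth and irreducible, and that the following hold.

1. Over $T_j$ there is a family of $\mathbb Q$-factorial terminal crepant models of the fibers. Here we use the openness of $\mathbb Q$-factoriality [KM92, Thm. 12.1.10].
2. There is a relative generator $\omega$ of $N(K+B)$. There is also a smooth projective family $V_t$, for $t\in T_j$, of models of an irreducible component of the cover defined by $\theta^N=\omega$.

Since the pairs are klt, $\theta$ is a holomorphic top form on $V_t$. Let $H_t$ be the smallest rational Hodge substructure of the middle cohomology of $V_t$ containing $\theta$. Equip it with its integral lattice and the cup product.

Pullback by a birational morphism of smooth projective varieties embeds integral middle cohomology isometrically as a direct summand. Hence the polarized integral Hodge structure $H_t$ depends only on the crepant birational class of $(S_t,B_t)$. For very general $t\in T_j$, it is the fiber of a variation $\mathbb H_j$ on $T_j$.

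**Proposition 3.3.** *There is an integer $\nu$ such that every crepant birational class contains at most $\nu$ points of $T(\mathbb C)$.*

*Proof.* Let $e(t)$ be the number of members of $\mathcal P$ crepant birational to $(S_t,B_t)$. It suffices to bound $e$.

Each such member is the ample model of a Weil divisor class on a terminal model of $S_t$. The class group is countable, since $h^1(\mathcal O)=0$. So each crepant birational class in $T(\mathbb C)$ is countable.

In particular, the moduli part on $T_j$ is big by [Amb05, Thm. 3.3], and the period map of $\mathbb H_j$ is generically immersive. Choose a countable algebraically closed subfield $k_0\subset\mathbb C$ such that, at every $k_0$-generic point $t$ of each $T_j$, the period map is immersive and $H_t=\mathbb H_{j,t}$. The $k_0$-generic points of $T_j$ are conjugate under $\operatorname{Aut}(\mathbb C/k_0)$, so $e$ takes a single value $e_j$ on them.

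*Claim 1: $e(t)\le e_j$ for all $t\in T_j$.*

Choose a smooth curve mapping to $T_j$ whose image contains $t$ and a $k_0$-generic point. All but countably many of its points are $k_0$-generic. Take finitely many distinct members of $\mathcal P$ in the class of $t$, and deform each of them along the curve by Lemma 3.2.

A generic isomorphism between two families of polarized klt CY pairs over a curve extends to the special fibers; see [Bou14] or the argument in [ABB+, §2.3]. Hence the general fibers of our deformations remain pairwise non-isomorphic. The claim follows.

*Claim 2: each $e_j$ is finite.*

We use descending induction on $\dim T_j$. Let $t\in T_j$ be $k_0$-generic, and let $t'\in T_k$ lie in its class. The class is countable and stable under $\operatorname{Aut}(\mathbb C/k_0(t))$, so $t'$ is algebraic over $k_0(t)$. By symmetry, $k_0(t')$ has transcendence degree $\dim T_j$ over $k_0$. In particular, $\dim T_k\ge\dim T_j$.

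If the inequality is strict for some $t'$, then $e_j=e(t')\le e_k<\infty$, by Claim 1 and induction.

Otherwise, every $t'$ in the class is $k_0$-generic in its stratum, and so $\mathbb H_{k,t'}\cong H_t$. The locus in $T_k$ where $\mathbb H_k$ is isomorphic to a fixed polarized integral Hodge structure is algebraic [CDK95]. Each $t'$ is an isolated point of this locus, because the period map is immersive there. Thus there are only finitely many $t'$.

The two claims give $e\le\max_je_j<\infty$. ∎

*Proof of Theorem 3.1.* Since $T$ is defined over $\overline{\mathbb Q}$, Proposition 3.3 also holds for $T(\overline K)$. Choose $\tau\in T(\overline K)$ in the class of $(S,B)$. All Galois conjugates of $\tau$ lie in the same class, so $\tau$ has degree at most $\nu$ over $K$. ∎

## 4. Bounded families

In this section, we combine the previous result with b-semiampleness.

**Lemma 4.1.** *Let $(\mathcal S,\mathcal B)\to T$ be a family of klt CY pairs over a reduced scheme of finite type over $\mathbb C$, with a relative generator $\omega_T$ of $N(K+\mathcal B)$. There is a multiple $I$ of $N$ such that $\mu(S_\tau,\omega_\tau)$ is $I$-free over $L$, for every finitely generated field $L/\mathbb C$ and every $\tau\in T(L)$.*

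*Proof.* By Noetherian induction, we may assume that $T$ is smooth and irreducible, and we may shrink it. By [BFMT, Thm. 1.5], the moduli part of the family is b-semiample. So (2.2) holds at the generic point of $T$, for some multiple $I$ of $N$ and some $g_i\in\mathbb C(T)^*$. Shrink $T$ so that the $g_i$ are units.

Add a small multiple of a relatively ample divisor and apply the properness theorem of [KX20]. After shrinking again, we get a finite cover $T'\to T$ and a smooth projective compactification $\overline T{}'$ over which the family extends to a family of slc CY pairs.

Locally on $\overline T{}'$, write $\omega_T^k=u\,\omega_0$, where $\omega_0$ is a generator and $u$ is a rational function. Local stability is preserved by base change. Hence, for any field-valued point $\tau$ of $T'$ and any $v$ centered in this open set,
$$\mu(S_\tau,\omega_\tau)(v)=v(\tau^*u)/kN.\tag{4.1}$$

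Applied to the generic point, (4.1) shows that the functions $g_i^{kN}u^I$ are regular and have no common zero. Applied to a lift of an arbitrary $\tau\in T(L)$, it then gives $\min_iv(\tau^*g_i)=-I\mu(S_\tau,\omega_\tau)(v)$. ∎

**Proposition 4.2.** *There is an integer $I=I(c,N,d)$ with the following property. Let $(S,B)$ be a CY pair over $\overline K$ that is crepant birational to a member of $\mathcal P(c,N,d)$, and let $\omega$ generate $H^0(N(K_S+B))$. If $(S,\omega)$ is invariant, then $\mu(S,\omega)$ is $I$-free over $K$.*

*Proof.* The proof of Theorem 3.1 gives a point $\tau\in T(L)$, with $[L:K]\le\nu$, such that $(S,\omega)$ is equivalent to $(S_\tau,a\omega_\tau)$ for some $a\in\overline K{}^*$.

For $\sigma\in G_L$, invariance gives a crepant self-map of $S_\tau$ that multiplies $\omega_\tau$ by $\sigma(a)/a$. Thus $a^{N'/N}\in L$, with $N'$ as in Theorem 2.1. By Lemma 4.1, $\mu(S,\omega)$ is $I'$-free over $L$ for a bounded $I'$. Lemma 2.4 descends this to $K$. ∎

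## 5. Abelian and symplectic factors

In this section, we prove the analogue of Proposition 4.2 for varieties with no Calabi–Yau factor. No polarization is assumed to be bounded.

**Proposition 5.1.** *There is an integer $I=I(c,N)$ with the following property. Let $Q$ be a canonical projective variety over $\overline K$ of dimension $n\le c$, with $NK_Q\sim0$ and with no Calabi–Yau factor. Let $\omega$ generate $H^0(NK_Q)$. If $(Q,\omega)$ is invariant, then $\mu(Q,\omega)$ is $I$-free over $K$.*

*Proof.* Below, "bounded" means bounded in terms of $c$ and $N$.

Let $V$ be a resolution of the index one cover of $Q$, and write $\omega=\theta^N$ on $V$. Spread $(V,\theta)$ out to a smooth projective family over a smooth variety $Z$ whose function field is finite and Galois over $K$. Let $\mathbb H$ be the smallest subvariation of the middle cohomology containing $\theta$, and let $H_{\mathbb Z}$ be its lattice. The rank is bounded by Theorem 2.1(2).

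Let $\mathbf G$ be the generic Mumford–Tate group. Let $\mathbb D$ be the $\mathbf G(\mathbb R)^+$-orbit containing the image of the lifted period map, and let $\lambda=F^n$ be the Hodge line bundle on $\mathbb D$.

*Step 1: the domain and the Hodge line bundle.* A very general fiber of $Q$ is covered by $A\times\prod P_i$, with $A$ abelian of dimension $a$ and $P_i$ symplectic of dimension $2n_i$. Let $U_i$ be the Hodge structure of K3 type generated by the symplectic form on a resolution of $P_i$. Then $H_{\mathbb Q}$ is isomorphic to the substructure of
$$\textstyle\bigwedge^aH^1(A)\otimes\bigotimes_i\operatorname{Sym}^{n_i}U_i$$
generated by the top Hodge line.

Hence $\mathbf G$ is a quotient of the Mumford–Tate group of $H^1(A)\oplus\bigoplus U_i$. Its Lie algebra has only the types $(-1,1)$, $(0,0)$ and $(1,-1)$, so $\mathbb D$ is Hermitian symmetric. Write $\mathbf G^{\rm ad}=\prod\mathbf G_j$ with each $\mathbf G_j$ simple over $\mathbb Q$, and correspondingly $\mathbb D=\prod\mathbb D_j$. Let $\kappa_j$ be the canonical bundle of $\mathbb D_j$.

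The Lie algebra $\mathfrak g^{\rm der}$ lifts to a direct factor of the Lie algebra of the larger Mumford–Tate group. So it acts on $H^1(A)$ and on each $U_i$. Let $E\in\mathfrak g^{\rm der}_{\mathbb C}$ be the element defining its Hodge grading. An element $\xi$ of type $(0,0)$ acts on $\lambda$ by
$$\operatorname{tr}_{H^1(A)}(E\xi)+\sum_i\tfrac{n_i}2\operatorname{tr}_{U_i}(E\xi).$$
It acts on $\kappa_j$ by $\frac12\operatorname{tr}_{\mathfrak g_j}(\operatorname{ad}E\operatorname{ad}\xi)$.

On a complex simple factor, every trace form is a nonnegative rational multiple of the Killing form. Our representations are defined over $\mathbb Q$, so these multiples agree on Galois conjugate factors. Thus $\lambda=\sum a_j\kappa_j$ as weights, with $a_j\in\mathbb Q_{\ge0}$.

On an irreducible Hermitian domain, the canonical bundle is at most $(\dim+1)$ times the fundamental weight. So the $a_j$ have a bounded common denominator $m$. We obtain a $\mathbf G^{\rm der}(\mathbb R)^+$-equivariant isomorphism
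$$\lambda^m\cong\textstyle\bigotimes_j\kappa_j^{ma_j}.\tag{5.1}$$
It is unique up to a scalar, and it identifies the invariant metrics up to a constant.

*Step 2: the group.* Let $\Gamma$ be the group of *all* isometries of $H_{\mathbb Z}$ that preserve $\mathbb D$. It normalizes $\mathbf G$. Let $\Gamma'\subset\Gamma$ consist of the elements that are congruent to the identity modulo 3 and act on $\mathbf G^{\rm ad}$ through $\mathbf G^{\rm ad}(\mathbb Q)^+$. The index $[\Gamma:\Gamma']$ is bounded.

The image $\Gamma_j$ of $\Gamma'$ in $\mathbf G_j(\mathbb Q)^+$ is neat. It is also arithmetic, since it preserves a lattice in $\mathfrak g_j$ and contains the image of an arithmetic subgroup of $\mathbf G^{\rm der}$. The action of $\Gamma$ on $\mathbb D$ has finite kernel, so $\Gamma\cap\mathbf G^{\rm der}(\mathbb R)^+$ has finite index in $\Gamma$.

Consequently, $\Gamma'$ multiplies (5.1) by a character $\chi$ of finite order. We claim that this order is bounded. Write $\gamma\in\Gamma'$ as $gz$, where $g\in\mathbf G^{\rm der}(\mathbb R)^+$ lifts the image of $\gamma$ in $\mathbf G^{\rm ad}(\mathbb Q)$. The center of $\mathbf G^{\rm der}$ has bounded order, so the entries of $g$ and $z$ lie in a number field of bounded degree. The element $z$ fixes $\mathbb D$ pointwise and acts on $\lambda$ by one of its eigenvalues $\zeta$. Thus $\chi(\gamma)=\zeta^{\pm m}$ is a root of unity of bounded degree, which proves the claim.

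Replacing $m$ by a bounded multiple, we may assume that (5.1) is $\Gamma'$-equivariant.

*Step 3: automorphic forms.* Let $X_j^*$ be the Baily–Borel compactification of $\Gamma_j\backslash\mathbb D_j$. Let $\Delta_j$ be the reduced divisorial part of its boundary. By [Mum77, Prop. 3.4], $K_{X_j^*}+\Delta_j$ is an ample Cartier divisor extending $\kappa_j$. It pulls back to the log canonical divisor of a smooth toroidal compactification, so $(X_j^*,\Delta_j)$ is lc.

Effective base point freeness for lc pairs [Fuj09, Thm. 1.1] shows that a multiple of $K_{X_j^*}+\Delta_j$ depending only on the dimension is free. Take products of generating sections and apply (5.1). This gives $\Gamma'$-invariant sections $s_1,\dots,s_r$ of $\lambda^I$, for a bounded $I$ divisible by $N$.

Enlarge the cover $Z$ so that its monodromy lies in $\Gamma'$. Then $g_i=s_i/\theta^I$ is a holomorphic function on $Z$.

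Let $P$ be a prime divisor on a smooth projective model of $Z$, and take a general transversal disc with coordinate $t$. The period maps extend over this disc [Bor72]. The invariant metrics have logarithmic growth on toroidal compactifications [Mum77, Thm. 3.1]. Hence $\max_i\|s_i\|$ is bounded above and below by powers of $|\log|t||$. On the other hand, by [BJ17, Thm. A],
$$\|\theta\|^2=\int_{V_t}|\theta|^2\asymp|t|^{2\mu(Q,\omega)(\operatorname{ord}_P)}\,|\log|t||^k$$
for some $k$. Therefore the $g_i$ are rational functions, and they satisfy (2.2).

*Step 4: descent.* Let $\sigma\in G_K$. Invariance gives, over a small analytic open subset of $Z$, an isomorphism $\sigma^*\mathbb H\cong\mathbb H$ of polarized integral variations that preserves $\theta^N$. In local markings it is an isometry of $H_{\mathbb Z}$. It normalizes the generic Mumford–Tate group and takes a point of $\mathbb D$ to a point of $\mathbb D$. Hence it lies in $\Gamma$.

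The tuple $(g_i)$ therefore takes at most $[\Gamma:\Gamma']$ values on a general Galois orbit in $Z$. Lemma 2.4 completes the proof. ∎

## 6. Splitting the source

In this section, we express the moduli part of a klt CY pair in terms of the base and the fiber of its MRC fibration.

Fix $c$ and $N$, and let $N'$ be as in Theorem 2.1(1). For a pair covered by that statement, put
$$\ell(S):=H^0(S,N'(K_S+B)).$$
A crepant birational map induces an isomorphism of these lines, and the isomorphism does not depend on the chosen map.

**Proposition 6.1.** *Let $(S,B)$ be a klt CY pair over $\overline K$ of dimension at most $c$, with $N(K_S+B)\sim0$.*

1. *The general fibers of its MRC fibration are isomorphic to a single rationally connected klt CY pair $(R,B_R)$, and $N(K_R+B_R)\sim0$.*
2. *The base has a minimal model $Q$ with $K_Q\sim_{\mathbb Q}0$.*
3. *There is a canonical isomorphism $\ell(S)\cong\ell(R)\otimes\ell(Q)$. If it sends $\omega$ to $\omega_R\otimes\omega_Q$, then*
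$$\mu(S,\omega)=\mu(R,\omega_R)+\mu(Q,\omega_Q).$$

*Proof.* The MRC fibration of a klt pair is almost holomorphic by [HM07]. Let $Z$ be a smooth projective model of its base. Let $p:\widetilde S\to S$ and $h:\widetilde S\to Z$ be the projections from the normalized graph, and give $\widetilde S$ the crepant sub-boundary. The canonical bundle formula gives
$$K_Z+B_Z+M_Z\sim_{\mathbb Q}0.$$

Choose $Z$ so high that the moduli part descends to the nef divisor $M_Z$, and that every vertical prime divisor of $S$ dominates a divisor of $Z$. Call a prime divisor of $Z$ *invisible* if no divisor of $S$ dominates it. The pullback of an invisible divisor is $p$-exceptional. Since $B\ge0$, every negative component of $B_Z$ is invisible.

Let $C\subset S$ be a general complete intersection of very ample divisors. Then $B_Z\cdot h_*C\ge0$ and $M_Z\cdot h_*C\ge0$. Also $K_Z\cdot h_*C\ge0$, since $K_Z$ is pseudo-effective [GHS03, BDPP]. The three numbers sum to zero, so they all vanish. It follows that every component of $B_Z$ is invisible, and that the nef divisor $M_Z$ is numerically trivial.

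By [Amb05, Thm. 3.3], the fibration becomes a product over an open subset of a generically finite Galois cover $Z'\to Z$. This proves (1).

Choose generators $\omega\in\ell(S)$ and $\omega_R\in\ell(R)$. On $R\times Z'$ we have $\omega=\omega_R\boxtimes\eta$ for an $N'$-form $\eta$ on $Z'$. The Galois group acts on the fibers through automorphisms of $(R,B_R)$, and these fix $\omega_R$. So $\eta$ descends to $Z$. A constant family with a constant form has zero moduli part. By Lemma 2.2(1), applied over the ground field $\overline K$, this gives
$$\operatorname{div}\eta=-N'B_Z.$$

Thus $h^*\operatorname{div}\eta$ is $p$-exceptional and pseudo-effective. Such a divisor is effective, by Lazarsfeld's appendix to [KL09]. Hence $\eta$ is regular and $K_Z$ has numerical dimension zero. Statement (2) follows from [Gon11], and $\eta$ generates $\ell(Q)$.

The assignment $\omega\mapsto\omega_R\otimes\eta$ is independent of the trivialization and of the crepant models used, because crepant self-maps act trivially on $\ell(R)$ and $\ell(Q)$. The formula for $\mu$ follows from Lemma 2.2(1) and (2), applied to $R\times Z'\dashrightarrow S$ and $Z'\dashrightarrow Q$. ∎

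## 7. Proofs of the main theorems

In this section, we assemble the results of Sections 4–6.

*Proof of Theorem 1.2.* We may assume that $N$ is even. Put $K=\mathbb C(Y)$, and choose a generator $\omega$ of $H^0(N(K_{X_\eta}+D_\eta))$. Take a dlt modification of the generic fiber over $K$. Let $(S,B)$ be the source over $\overline K$, with residue $\omega_S$. Then $N(K_S+B)\sim0$.

By Lemma 2.2(3), $(S,\omega_S)$ is invariant. By the same lemma and (2.1), it suffices to show that $\mu(S,\omega_S)$ is $I$-free over $K$ for a bounded $I$.

Let $R$ and $Q$ be as in Proposition 6.1. Their crepant birational classes are determined by that of $(S,B)$, so both are invariant. Thus $G_K$ acts continuously and semilinearly on the lines $\ell(S)$, $\ell(R)$ and $\ell(Q)$, and the isomorphism of Proposition 6.1(3) is equivariant.

By Hilbert's Theorem 90, $\ell(R)$ has a fixed generator $\omega_R$. The element $\omega_S^{N'/N}$ is fixed, so it equals $\omega_R\otimes\omega_Q$ with $\omega_Q$ fixed. Therefore $(R,\omega_R)$ and $(Q,\omega_Q)$ are invariant, and
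$$\mu(S,\omega_S)=\mu(R,\omega_R)+\mu(Q,\omega_Q).$$

Rationally connected klt CY pairs of bounded dimension and index are bounded up to isomorphism in codimension one [BDCS24, HJ24]. They also satisfy $h^1(\mathcal O)=h^2(\mathcal O)=0$. So $(R,B_R)$ is crepant birational to a member of $\mathcal P(c,N',d')$, where $d'$ depends only on $c$ and $N$. Proposition 4.2 applies to the first summand.

To the second summand we apply Proposition 5.1 in case (1), and Proposition 4.2 in case (2). Take $I$ to be a common multiple of $N$ and the resulting constants. ∎

*Proof of Theorem 1.1.* Take $N=N(\Lambda)$ from [FFMP, Thm. 6], which is unconditional in coregularity at most two. Here $Q$ is a smooth minimal variety of dimension at most two and Kodaira dimension zero. It has an étale cover that is an abelian variety or a K3 surface. So case (1) of Theorem 1.2 applies. ∎

*Proof of Corollary 1.3.* Choose a smooth model $Y'\to Y$ on which $\mathbf M$ descends, $IM_{Y'}$ is free, and $D_{Y'}$ has snc support. Since $(X,D)$ is lc, the coefficients of $D_{Y'}$ are at most one, and $D_Y\ge0$. For a general $G'\in|IM_{Y'}|$, the sub-pair $(Y',D_{Y'}+\frac1IG')$ is sub-lc. It is crepant to its pushforward on $Y$. Take $G$ to be the pushforward of $G'$. ∎

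## Appendix A. Degenerations of $\mathbb P^n$ with no 1-complement

In this appendix, we show that the existence of 1-complements on klt degenerations of $\mathbb P^2$ does not extend to dimension four or more. We do not know the answer in dimension three.

**Theorem A.1.** *For every $n\ge4$, there is a klt Fano variety $X_0$ that admits a $\mathbb Q$-Gorenstein smoothing to $\mathbb P^n$ and such that $(X_0,D)$ is not lc for any $D\in|-K_{X_0}|$.*

*Proof.* Put
$$w_0=x_1^{n-2}x_{n-1}+x_2^{n-1}+\dots+x_{n-2}^{n-1},\qquad w=w_0+x_0h.$$
Here $h\in\mathbb C[x_0,\dots,x_n]$ is a general form of degree $n-2$. Let $g$ be a general form of degree $n$. Consider the family of complete intersections
$$X_t=\{w=ty,\ \ x_0y-g=tz\}\subset\mathbb P(1^{n+1},n-1,n).$$
For $t\ne0$ we can eliminate $y$ and $z$, so $X_t\cong\mathbb P^n$. The affine cone over $X_0$ is $Z\times\mathbb A^1_z$, where $Z=\{w=0,\ x_0y=g\}$. The $\mathbb G_m$-action is free outside $\{x=0\}$, which has codimension at least two. Thus the family is $\mathbb Q$-Gorenstein, with anticanonical class $\mathcal O(n+1)$.

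*Claim 1: $X_0$ is klt.*

The lc threshold of $w_0$ is $\lambda=\frac1{n-2}+\frac{n-3}{n-1}$, and $1-\frac1{n-1}<\lambda<1$. Fix a rational $s$ with $1-\lambda<s<\frac1{n-1}$. Let $W=\{w=0\}$ and $H=\{x_0=0\}$ in $\mathbb P^n$.

By inversion of adjunction, $(\mathbb P^n,H+(1-s)\{w_0=0\})$ is plt. The divisor $W$ is general in a linear system with base ideal $(x_0,w_0)$, and
$$\min(v(x_0),v(w_0))\le s\,v(x_0)+(1-s)\,v(w_0).$$
Hence $(\mathbb P^n,W+(1-s)H)$ is plt. It follows that $(W,(1-s)\{x_0=0\}+s\{g=0\})$ is klt. Its anti-log-canonical class is $(1-s(n-1))H$, which is ample. So the corresponding pair on the affine cone $\widehat W$ is klt.

The complete intersection $Z$ is isomorphic to $\widehat W$ over $x_0\ne0$, and it is smooth at the generic points of $\{x_0=0\}$. So it is normal. Comparing Poincaré residues gives
$$A_Z(v)=A_{\widehat W}(v)-v(x_0)$$
for every divisorial valuation $v$ centered on $Z$. Such a valuation satisfies $v(g)\ge v(x_0)$. Therefore
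$$A_Z(v)\ge A_{\widehat W}(v)-(1-s)v(x_0)-s\,v(g)>0,$$
which proves the claim.

*Claim 2: no anticanonical divisor is lc.*

At a general point of the line $x_0=\dots=x_{n-2}=0$, the variety $W$ is smooth, $g\neq0$, and $H|_W$ has lc threshold $\lambda$. Let $E$ be a divisor centered on this line that computes the threshold.

On $\widehat W$, let $v$ be the monomial combination of the order of vanishing at the vertex, with weight 1, and of $E$, with weight $(n-1)/\operatorname{ord}_E(H)$. Then
$$v(x_0)=v(g)=n,\qquad\min_iv(x_i)=1,\qquad A_{\widehat W}(v)=2+(n-1)\lambda.$$
So $v$ is centered on $Z$, and $A_Z(v)<1$. Extend $v$ to $Z\times\mathbb A^1_z$ by the Gauss valuation. Its center is not the vertex.

Since $n\ge4$, no monomial in $y$ and $z$ alone has degree $n+1$. Every anticanonical section $F$ therefore lies in the ideal $(x_0,\dots,x_n)$, and $v(F)\ge1>A_Z(v)$. Hence $(X_0,\{F=0\})$ is not lc. ∎
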